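\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\Tr}{Tr}

\title{On the Brown--Erd\H{o}s--S\'{o}s problem for six edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $f_r(n,v,e)$ be the largest number of edges in an $r$-uniform hypergraph on $n$ vertices in which no $v$ vertices contain $e$ edges. The lower bound $f_r(n,e(r-2)+3,e)\ge n^{2-o(1)}$ is conjectured for all $r,e\ge3$. It has been proved for $e=3,4,5,7,8$, while for $e=6$ the known exponent has stayed at the probabilistic value $9/5$. We settle this case for every $r$. In particular,
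\begin{align*}
f_3(n,9,6)=n^{2-o(1)}.
\end{align*}
We also construct $3$-uniform hypergraphs with $\Omega(n^2)$ edges and no subhypergraph of minimum degree at least $2$ on at most $10$ vertices, which disproves a conjecture of Solymosi and Solymosi. Both constructions come from cubic equations over finite fields.
\end{abstract}

\section{Introduction}
An $r$-graph is an $r$-uniform hypergraph. Let $f_r(n,v,e)$ be the largest number of edges in an $n$-vertex $r$-graph in which any $e$ distinct edges span more than $v$ vertices. Brown, Erd\H{o}s and S\'{o}s \cite{BES} began the study of this function in 1973, and proved by a probabilistic argument that
\begin{align}\label{eq:BES}
f_r(n,v,e)=\Omega\big(n^{\frac{er-v}{e-1}}\big).
\end{align}
For $v=e(r-2)+2$ this gives the correct order $n^2$. One more vertex makes the problem much harder. The $(6,3)$-theorem of Ruzsa and Szemer\'{e}di \cite{RS} states that $n^{2-o(1)}\le f_3(n,6,3)=o(n^2)$, and Erd\H{o}s, Frankl and R\"{o}dl \cite{EFR} extended it to all $r$. The same behaviour is expected for any number of edges.

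\begin{conjecture}[see \cite{AS,GeS}]\label{conj:BES}
For all $r,e\ge3$,
\[n^{2-o(1)}\le f_r(n,e(r-2)+3,e)=o(n^2).\]
\end{conjecture}

Our subject is the lower bound. Ge and Shangguan \cite{GeS} proved it for $e=4,5,7,8$ and all $r$. The case $e=6$ is missing because of the $3\times3$ grid, whose three rows and three columns are six triples on nine points. A construction for $e=6$ has to exclude it, and the Ruzsa--Szemer\'{e}di construction does not.

F\"{u}redi and Ruszink\'{o} \cite{FR} found linear $r$-graphs with $n^{2-o(1)}$ edges and with no triangle and no $r\times r$ grid for every $r\ge4$, and left the case $r=3$ open. Gishboliner and Shapira \cite{GiS} found linear $3$-graphs with $\Omega(n^2)$ edges and no $3\times3$ grid, and Solymosi \cite{Sol} improved the constant. These dense examples necessarily contain triangles, and the following problem remained.

\begin{problem}[see \cite{GeS,GiS}]\label{prob}
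Is $f_3(n,9,6)\ge n^{2-o(1)}$? More generally, is $f_r(n,6r-9,6)\ge n^{2-o(1)}$ for every $r\ge3$?
\end{problem}

To our knowledge, the best previous bound is $\Omega(n^{9/5}(\log n)^{1/5})$, a logarithmic improvement of (\ref{eq:BES}) due to Shangguan and Tamo \cite{ST}. We answer Problem~\ref{prob} affirmatively.

\begin{theorem}\label{thm:main}
For every $r\ge3$ there is a constant $C$ such that, for all large $n$, there is a linear $n$-vertex $r$-graph with at least
\[n^2\exp\big(-C(\log n)^{2/3}\big)\]
edges in which, for each $e\in\{3,4,5,6\}$, any $e$ edges span more than $e(r-2)+3$ vertices.
\end{theorem}

Six edges through a common pair span at most $6r-10$ vertices, so $f_r(n,6r-9,6)=O(n^2)$. Hence the exponent is determined.

\begin{corollary}
For every $r\ge3$, $f_r(n,6r-9,6)=n^{2-o(1)}$.
\end{corollary}

Let $U_t(n,r)$ be the largest number of edges in an $n$-vertex $r$-graph in which different families of at most $t$ edges have different unions. It was shown in \cite{FR} that $U_r(n,r)=n^{2-o(1)}$ for $r\ge4$, whereas the bounds for $r=3$ were $\Omega(n^{5/3})$ and $O(n^2)$. Theorem~\ref{thm:main} closes this gap in the exponent too.

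\begin{corollary}\label{cor:union}
$U_3(n,3)=n^{2-o(1)}$.
\end{corollary}

Our second result concerns a proposed route to the upper bound in Conjecture~\ref{conj:BES}. A \emph{core} is a nonempty hypergraph of minimum degree at least $2$. Solymosi and Solymosi \cite{SS} proved that every large $3$-graph with $cn^2$ edges contains a core on at most $15$ vertices. They made the following conjecture and observed that it would imply $f_3(n,9,6)=o(n^2)$.

\begin{conjecture}[\cite{SS}]\label{conj:core}
For every $c>0$ and all large $n$, every $n$-vertex $3$-graph with at least $cn^2$ edges contains a core on at most $9$ vertices.
\end{conjecture}

We show that this is false, even with $10$ in place of $9$.

\begin{theorem}\label{thm:core}
There are $n$-vertex $3$-graphs with $\Omega(n^2)$ edges and no core on at most $10$ vertices.
\end{theorem}

We use the strategy by which Zhang, Xu and Ge \cite{ZXG} constructed graphs without the $1$-subdivision of $K_{3,30}$. They define incidence by cubic equations, eliminate the vertices of a forbidden configuration, and confine one coordinate to a set on which the remaining factors cannot vanish. Their set is an interval, and their field is chosen so that $x^2+xy+y^2$ has no nontrivial zero. For Theorem~\ref{thm:main} we take a Behrend set instead of an interval, as in \cite{RS,EFR}. The new step is to chain many copies of the Ruzsa--Szemer\'{e}di construction by cubic terms, so that a grid in one copy makes the equations of the next copy inconsistent. For Theorem~\ref{thm:core} the restriction is a trace condition in characteristic $2$. The closest earlier example there is the algebraic grid-free construction of \cite{GiS}.

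Section~\ref{pre} contains three preliminary lemmas. Theorem~\ref{thm:main} and Corollary~\ref{cor:union} are proved in Section~\ref{sec:main}, and Theorem~\ref{thm:core} in Section~\ref{sec:core}. Section~\ref{conclusion} lists some remaining questions.

\section{Preliminaries}\label{pre}
A hypergraph is \emph{linear} if any two edges share at most one vertex. We write $[r]=\{1,\dots,r\}$.

\begin{definition}
In a linear hypergraph, a \emph{triangle} consists of three edges that meet pairwise in three distinct vertices. A \emph{grid} consists of six distinct edges $E_1,E_2,E_3,E_1',E_2',E_3'$ such that each $E_i$ meets each $E_j'$ in a vertex $v_{ij}$, and no vertex is repeated in a row or a column of the matrix $(v_{ij})$.
\end{definition}

The first lemma reduces Theorem~\ref{thm:main} to these two configurations. Reductions of this kind appear in \cite{GeS,GiS}.

\begin{lemma}\label{lem:reduce}
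In a linear $r$-graph with no triangle and no grid, any $e$ edges span more than $e(r-2)+3$ vertices, for each $e\in\{3,4,5,6\}$.
\end{lemma}
\begin{proof}
Suppose that $e$ edges span at most $e(r-2)+3$ vertices. For each of these vertices $v$, choose a tree $T_v$ whose nodes are the $d_v$ edges containing $v$. Let $\Gamma$ be the union of the trees. By linearity they are edge-disjoint, so $\Gamma$ is a graph with $e$ nodes and $\sum_v(d_v-1)\ge2e-3$ edges.

Three pairwise intersecting edges of the $r$-graph have a common vertex. Thus a triangle of $\Gamma$ would lie in a single tree, which is impossible. Mantel's theorem gives $2e-3\le e^2/4$, so $e=6$. By the case of equality in that theorem, $\Gamma=K_{3,3}$.

Let the sides of $\Gamma$ be $\{E_i\}$ and $\{E_j'\}$, and let $E_i\cap E_j'=\{v_{ij}\}$. If this is not a grid, we may assume that $v_{11}=v_{21}=v$. Since $E_2'$ meets both $E_1$ and $E_2$, it also contains $v$. Then the cycle $E_1E_1'E_2E_2'$ lies in $T_v$, a contradiction.
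\end{proof}

The second lemma is a standard form of Behrend's construction.

\begin{lemma}[\cite{Beh}]\label{lem:Behrend}
Fix an integer $M\ge2$. For every large prime $p$ there is a set $S\subseteq\F_p$ with $|S|\ge p\exp(-O_M(\sqrt{\log p}))$ and the following property. If $\lambda_1,\lambda_2,\lambda_3$ are nonzero integers with sum $0$ and $|\lambda_i|\le M$, and $s_1,s_2,s_3\in S$ satisfy $\sum\lambda_is_i=0$, then $s_1=s_2=s_3$.
\end{lemma}
\begin{proof}
Put $d=\lfloor\sqrt{\log p}\rfloor$ and $h=\lfloor p^{1/d}/M\rfloor$. Consider the integers with $d$ digits in base $Mh$, all in $\{0,\dots,h-1\}$. Let $S$ consist of those whose digits have the most frequent sum of squares. Then $|S|\ge h^d/(dh^2)$, which is of the required size. The equation can be rearranged as $\lambda s+\mu s'=(\lambda+\mu)s''$ with $\lambda,\mu\ge1$ and $\lambda+\mu\le M$. Both sides are less than $p$ and there are no carries, so the equation holds for the digit vectors. These lie on a sphere, so they are equal.
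\end{proof}

A \emph{pattern} is a $3\times3$ matrix $(c_{ij})$ with entries in $[r]$ and no repetition in a row or a column. It is \emph{Latin} if it has only three different entries. Given $b_1,\dots,b_r$, we associate with a pattern the nine linear equations
\begin{align}\label{eq:system}
x_i+b_{c_{ij}}a_i=x_j'+b_{c_{ij}}a_j'\qquad(1\le i,j\le3)
\end{align}
in the twelve unknowns $x_i,a_i,x_j',a_j'$. Every pattern is Latin when $r=3$, so the third lemma is needed only for $r\ge4$.

\begin{lemma}\label{lem:rank}
Let $b_1,\dots,b_r$ be indeterminates. If a pattern is not Latin, then the system (\ref{eq:system}) has rank $9$ over $\mathbb{Q}(b_1,\dots,b_r)$.
\end{lemma}
\begin{proof}
Let $(\omega_{ij})\ne0$ be a linear dependence among the equations, and put $B=(b_{c_{ij}})$. Suppose that a row or column of $B$ has entries $(u,v,w)$. The corresponding entries of $\omega$ are orthogonal to $(1,1,1)$ and $(u,v,w)$, so they are proportional to
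\begin{align}\label{eq:prop}
(v-w,\ w-u,\ u-v).
\end{align}
One zero entry would therefore force $\omega=0$, so all $\omega_{ij}$ are nonzero.

We first show that no permutation of rows and columns brings $B$ to the form
\begin{align}\label{eq:intercalate}
\begin{pmatrix}u&v&d\\ v&u&d'\\ g&g'&h\end{pmatrix}.
\end{align}
Suppose otherwise, and put $m(t)=(v-t)/(t-u)$. Computing $\omega_{11}\omega_{22}/(\omega_{12}\omega_{21})$ by rows and by columns gives $m(d)m(d')=m(g)m(g')$. Unique factorization yields $\{d,d'\}=\{g,g'\}$. After exchanging the first two rows and renaming if necessary, we have $g=d$ and $g'=d'$. By (\ref{eq:prop}) we may then scale $\omega$ so that
\[\omega_{12}=\omega_{21}=1,\qquad \omega_{31}=\frac{u-v}{d-u},\qquad \omega_{32}=\frac{u-v}{d'-u}.\]
The third row now gives $(d'-u)(h-d)=(d-u)(d'-h)$. The monomial $dd'$ has coefficient $-1$ on the left and $1$ on the right, a contradiction.

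Next we show that any row and any column of $B$ have the same set of entries, which means that the pattern is Latin. It suffices to treat the first row $(u,v,d)$ and the third column. Let $\nu_{ij}$ be the exponent of the prime $u-v$ in $\omega_{ij}$. By (\ref{eq:prop}), $\nu$ is constant on a row or column unless it contains both $u$ and $v$. In that case $\nu$ is equal at $u$ and $v$, and larger by one at the third entry. Scale $\omega$ so that the first row of $\nu$ is $(0,0,1)$.

Suppose that the third column does not contain both $u$ and $v$. Then $\nu_{23}=\nu_{33}=1$. The first column has $u$ at the top, so $\nu_{i1}=0$ for some $i\in\{2,3\}$. Since $\nu_{i1}<\nu_{i3}$, the first two entries of row $i$ are $u$ and $v$, necessarily in the order $v,u$. This is the form (\ref{eq:intercalate}), a contradiction.
\end{proof}

\section{Construction of triangle-free and grid-free hypergraphs}\label{sec:main}
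Fix $r\ge3$. By Lemma~\ref{lem:rank}, we can choose distinct integers $b_1,\dots,b_r$, avoiding the zeros of finitely many nonzero polynomials, such that
\begin{itemize}
\item[(a)] the system (\ref{eq:system}) has rank $9$ for every non-Latin pattern;
\item[(b)] $b_i+b_j=b_k+b_l$ only if $\{i,j\}=\{k,l\}$.
\end{itemize}
Giving all $x_i,x_j'$ one value and all $a_i,a_j'$ another always solves (\ref{eq:system}). For a non-Latin pattern, the rational solution space is spanned by these trivial solutions and one more integer vector. Let $w\in\mathbb{Z}^6$ be the $(a,a')$-part of that vector. Choose $M\ge2$ to bound all $|b_i-b_j|$, and all $|w_i-w_j|$ for all non-Latin patterns.

Let $p$ be a sufficiently large prime in terms of these choices. Then the $b_i$ are distinct in $\F_p$, and (a) and (b) hold over $\F_p$. The three spanning vectors stay independent, so for a non-Latin pattern every solution over $\F_p$ satisfies
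\begin{align}\label{eq:collinear}
(a_1,a_2,a_3,a_1',a_2',a_3')=\alpha(1,\dots,1)+\beta w
\end{align}
for some $\alpha,\beta\in\F_p$. Let $S\subseteq\F_p$ be given by Lemma~\ref{lem:Behrend}. An \emph{$S$-line} is a polynomial $\ell(t)=x+at$ with $x\in\F_p$ and slope $a\in S$.

\begin{lemma}\label{lem:lines}
Let $b,b',b''$ be distinct members of $\{b_1,\dots,b_r\}$. If three $S$-lines satisfy $\ell_1(b)=\ell_2(b)$, $\ell_2(b')=\ell_3(b')$ and $\ell_3(b'')=\ell_1(b'')$, then $\ell_1=\ell_2=\ell_3$.
\end{lemma}
\begin{proof}
Adding the equations eliminates the constant terms, and the slopes satisfy
\[(b-b'')a_1+(b'-b)a_2+(b''-b')a_3=0.\]
By Lemma~\ref{lem:Behrend} the slopes are equal, and hence so are the lines.
\end{proof}

\begin{construction}\label{con:main}
Let $L\ge1$. The $r$-partite $r$-graph $H_{p,L}$ has parts $\{c\}\times\F_p^{L+1}$ for $c\in[r]$. For every $(x_1,\dots,x_{L+1})\in\F_p^{L+1}$ and $(a_1,\dots,a_L)\in S^L$ it has an edge, whose vertex in part $c$ has coordinates
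\begin{align}\label{eq:coord}
x_k+b_ca_k+b_c^2a_{k-1}^3\qquad(1\le k\le L+1).
\end{align}
Here $a_0=a_{L+1}=0$.
\end{construction}

We call $x_k+a_kt$ the \emph{$k$-th line} of the edge. Given two or more edges with different parameters, their \emph{splitting level} is the least $k$ for which their $k$-th lines are not all equal. At this level the last term of (\ref{eq:coord}) is the same for all of them. Therefore, if two of them meet in part $c$, their $k$-th lines agree at $b_c$. If the edges form a connected hypergraph, then $k\le L$, because the $(L+1)$-th lines are constant polynomials.

\begin{lemma}\label{lem:triangle}
Different parameters give different edges, and $H_{p,L}$ is linear and has no triangle.
\end{lemma}
\begin{proof}
Suppose that two edges with different parameters share two vertices. At their splitting level we get two different lines that agree at two points, which is impossible. The three intersection vertices of a triangle lie in different parts, since any two of them lie in a common edge. So the three lines at the splitting level of a triangle would contradict Lemma~\ref{lem:lines}.
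\end{proof}

Now suppose that $E_1,E_2,E_3,E_1',E_2',E_3'$ form a grid in $H_{p,L}$. Let $c_{ij}$ be the part in which $E_i$ meets $E_j'$. Then $(c_{ij})$ is a pattern. Let $k\le L$ be the splitting level of the six edges. From here on subscripts refer to these edges, and we write their $k$-th lines as
\[\ell_i(t)=x_i+a_it,\qquad \ell_j'(t)=x_j'+a_j't.\]
These $S$-lines satisfy (\ref{eq:system}) and are not all equal.

\begin{lemma}\label{lem:slopes}
We have $a_i\ne a_j'$ for all $i,j$.
\end{lemma}
\begin{proof}
Suppose that $a_1=a_1'$, so that $\ell_1=\ell_1'$. Since $c_{12}\ne c_{13}$, there is $j\in\{2,3\}$ with $c_{1j}\ne c_{21}$. Then $c_{21},c_{2j},c_{1j}$ are distinct, and Lemma~\ref{lem:lines} applied to $\ell_1,\ell_2,\ell_j'$ gives $\ell_1=\ell_2$. Each of $\ell_1',\ell_2',\ell_3'$ now agrees with this line at two points, so it equals this line. The same then holds for $\ell_3$. Thus all six lines are equal, a contradiction.
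\end{proof}

There are two cases, according to the pattern.

\subsection{The pattern is not Latin}\label{sub:nonlatin}
Suppose that the six slopes include three different values $s_1,s_2,s_3$. Let $w_1,w_2,w_3$ be the corresponding entries of $w$ in (\ref{eq:collinear}). They are distinct, and eliminating $\alpha$ and $\beta$ gives
\[(w_2-w_3)s_1+(w_3-w_1)s_2+(w_1-w_2)s_3=0.\]
This contradicts Lemma~\ref{lem:Behrend}.

Hence the slopes take at most two values. By Lemma~\ref{lem:slopes}, all $a_i$ equal some $a$ and all $a_j'$ equal some $a'\ne a$. Then (\ref{eq:system}) reads $b_{c_{ij}}(a-a')=x_j'-x_i$, which gives
\[b_{c_{11}}+b_{c_{22}}=b_{c_{12}}+b_{c_{21}}.\]
Since $c_{11}\notin\{c_{12},c_{21}\}$, this contradicts (b).

\subsection{The pattern is Latin}\label{sub:latin}
Let $c$ be one of the three entries of the pattern. It occurs once in each row and each column. Hence the vertices of $E_1,E_2,E_3$ in part $c$ are, in some order, the vertices of $E_1',E_2',E_3'$ in part $c$. It follows that, for $m=1,2$, the polynomial
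\[\sum_{i=1}^3\ell_i(t)^m-\sum_{j=1}^3\ell_j'(t)^m\]
vanishes at $t=b_c$. It has degree at most $2$ and three roots, so it is zero. The coefficient of $t^m$ gives
\begin{align}\label{eq:power}
a_1^m+a_2^m+a_3^m=(a_1')^m+(a_2')^m+(a_3')^m
\end{align}
for $m=1,2$.

We now use coordinate $k+1$, which exists because $k\le L$. Let $\tilde\ell_i$ and $\tilde\ell_j'$ be the $(k+1)$-th lines of the six edges. By (\ref{eq:coord}), the polynomial
\[\sum_{i=1}^3\big(\tilde\ell_i(t)+a_i^3t^2\big)-\sum_{j=1}^3\big(\tilde\ell_j'(t)+(a_j')^3t^2\big)\]
also vanishes at the three points $b_c$, so it is zero too. The coefficient of $t^2$ gives (\ref{eq:power}) for $m=3$.

As $p>3$, Newton's identities yield $\prod_i(t-a_i)=\prod_j(t-a_j')$. So $a_1=a_j'$ for some $j$, which contradicts Lemma~\ref{lem:slopes}.

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:union}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
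By Lemma~\ref{lem:triangle} and Subsections~\ref{sub:nonlatin} and \ref{sub:latin}, the $r$-graph $H_{p,L}$ is linear and has no triangle and no grid. So Lemma~\ref{lem:reduce} applies to it.

Given a large $n$, put $L+1=\lceil(\log n)^{1/3}\rceil$ and $P=(n/r)^{1/(L+1)}$. Choose a prime $p\in[P/2,P]$. Then $p\to\infty$ and $\log p\le(\log n)^{2/3}$. The number of vertices is $rp^{L+1}\le n$, and the number of edges is
\begin{align*}
p^{L+1}|S|^L&\ge\frac{p^{2(L+1)}}{p}\exp\big(-O_r(L\sqrt{\log p})\big)\\
&\ge\frac{n^2}{r^24^{L+1}p}\exp\big(-O_r(L\sqrt{\log p})\big)\ge n^2\exp\big(-O_r((\log n)^{2/3})\big).
\end{align*}
Adding isolated vertices completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:union}]
Only the lower bound is needed. Take the $3$-graph of Theorem~\ref{thm:main}. Suppose that two different families $\mathcal{A},\mathcal{B}$ of at most three edges have the same union, and let $A\in\mathcal{A}\setminus\mathcal{B}$, say. By linearity, $\mathcal{B}$ has three members, which meet $A$ in its three different vertices. They are pairwise disjoint, because there is no triangle. So the union has nine vertices, and $\mathcal{A}$ also consists of three disjoint edges. Every member of $\mathcal{B}$ meets $A$ and differs from it, so $\mathcal{A}\cap\mathcal{B}=\emptyset$. We have found six edges on nine vertices, a contradiction.
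\end{proof}

\section{Construction of dense $3$-graphs without small cores}\label{sec:core}
Let $q=2^m$ with $m$ odd, and let $\Tr:\F_q\to\F_2$ be the trace. Then
\begin{align}\label{eq:trace}
\Tr(u^2+u+1)=\Tr(1)=1\qquad\text{for all }u\in\F_q.
\end{align}
In particular, $u^2+uv+v^2\ne0$ unless $u=v=0$. Note also that $q-1$ is coprime to $6$.

\begin{construction}
The $3$-partite $3$-graph $G_q$ has parts $X,Y,Z$, which are disjoint copies of $\F_q^*,\F_q,\F_q$. A triple $(x,y,z)\in X\times Y\times Z$ is an edge if $\Tr(xy)=0$ and
\begin{align}\label{eq:edge}
z=x^2y+x.
\end{align}
\end{construction}

There are $3q-1$ vertices and $q(q-1)/2$ edges. An edge is determined by $(x,y)$, and also by $(x,z)$. If $(x,y,z)$ and $(x',y,z)$ were edges with $x\ne x'$, then (\ref{eq:edge}) would give $xy+x'y=1$, contrary to $\Tr(1)=1$. So $G_q$ is linear.

Equation (\ref{eq:edge}) is preserved by $(x,y,z)\mapsto(1/x,z,y)$. We may therefore exchange $Y$ and $Z$ in any calculation that does not use the trace condition.

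\begin{lemma}\label{lem:six}
$G_q$ has no subhypergraph with six edges in which every vertex has degree $2$.
\end{lemma}
\begin{proof}
The intersection graph of the six edges is a simple cubic graph, so it is $K_{3,3}$ or the triangular prism. The parts $X,Y,Z$ give a proper colouring of its edges.

For $K_{3,3}$ this colouring is a Latin square of order $3$. We can thus label the nine vertices so that the edges are the triples $(x_i,y_j,z_k)$ with $\{i,j,k\}=\{1,2,3\}$. Eliminating $z_k$ gives $x_i^2y_j+x_j^2y_i=x_i+x_j$. Multiply by $x_k^2$ and sum over the three pairs $\{i,j\}$. The left sides cancel, and we obtain
\[0=(x_1+x_2)(x_2+x_3)(x_3+x_1).\]
This is impossible, since the $x_i$ are distinct.

For the prism, the colour of each edge joining the two triangles is forced by the colours on either triangle. Hence the six edges have the form
\[(a,y,z),\ (x,b,z),\ (x,y,c),\qquad (a,y',z'),\ (x',b,z'),\ (x',y',c),\]
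with $x\ne x'$. The first three give $a^2y+a=x^2b+x$ and $c=x^2y+x$. Eliminating $y$, we get
\[a^2c=bx^4+(x+a)^3+a^3.\]
The same equation holds for $x'$. Put $d=x+x'$ and $u=(x+a)/d$. Adding the two equations and dividing by $d^3$ gives
\[bx+bx'=u^3+(u+1)^3=u^2+u+1.\]
The left side has trace $0$, because $(x,b,z)$ and $(x',b,z')$ are edges. This contradicts (\ref{eq:trace}).
\end{proof}

By the \emph{type} of a core with labelled vertices we mean the list of triples of labels that form edges.

\begin{lemma}\label{lem:shape}
Consider the cores of a fixed type whose vertices are $y_1,y_2,y_3\in Y$, $z_1,z_2,z_3\in Z$ and at least three vertices of $X$. For any given values of
\[\rho=\frac{y_1+y_3}{y_1+y_2},\qquad\sigma=\frac{z_1+z_3}{z_1+z_2},\]
there are fewer than $q$ such cores in $G_q$.
\end{lemma}
\begin{proof}
Put $\beta=y_1+y_2$ and $\delta=z_1+z_2$, and change coordinates by $y=y_1+\beta\eta$ and $z=z_1+\delta\zeta$. The $y_i$ become $0,1,\rho$, and the $z_i$ become $0,1,\sigma$. For fixed $x$, equation (\ref{eq:edge}) becomes $\zeta=\mu\eta+\kappa$, where $\mu=\beta x^2/\delta$ and $\kappa=(x^2y_1+x+z_1)/\delta$. Eliminating $x$ gives
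\begin{align}\label{eq:conic}
\kappa^2=\Big(\frac{y_1}{\beta}\Big)^2\mu^2+\frac{1}{\beta\delta}\,\mu+\Big(\frac{z_1}{\delta}\Big)^2.
\end{align}
Each vertex $x$ of the core lies in at least two edges, so its pair $(\mu,\kappa)$ is determined by the type and by $\rho,\sigma$. Different vertices $x$ have different values of $\mu$. Three of them therefore determine the three coefficients in (\ref{eq:conic}). Once $\beta$ is chosen, we recover $y_1,\delta,z_1$, and then every vertex.
\end{proof}

We shall show that $G_q$ has $O(q^2)$ cores on at most $10$ vertices. There are boundedly many types, so we may count each type separately. Suppose that such a core has $e$ edges and part sizes $s_1\le s_2\le s_3$. The degree condition and linearity give
\[2s_3\le e\le s_1s_2.\]
Hence the part sizes are $(2,s,s)$ with $2\le s\le4$, or $(3,3,3)$, or $(3,3,4)$.

\subsection{Part sizes $(2,s,s)$}
Here $e=2s$. The links of the two vertices in the first part are disjoint perfect matchings between the other two parts. Their union consists of cycles. Consider one of them, of length $2l$ with $2\le l\le4$, and read indices modulo $l$.

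If the two vertices are $a,a'\in X$, the cycle gives $a^2y_i+a=(a')^2y_{i+1}+a'$ for all $i$. The nonzero elements $d_i=y_i+y_{i+1}$ satisfy $a^2d_i=(a')^2d_{i+1}$, so $(a/a')^{2l}=1$. Since $q-1$ is coprime to $6$, we get $a=a'$, a contradiction.

If the two vertices are $b,b'\in Y$, the cycle gives
\begin{align}\label{eq:cycle}
bx_i^2+b'x_{i+1}^2=x_i+x_{i+1}
\end{align}
for all $i$. Summing over $i$, we find that $\sum x_i=0$. This rules out $l=2$. If $l=4$, then $d=x_1+x_3=x_2+x_4$ is nonzero, but adding the equations for $i=1,3$ gives $(b+b')d^2=0$. Hence every cycle has $l=3$, and $s=3$. Now $x_3=x_1+x_2$, and the equations (\ref{eq:cycle}) for $i=1,2$ form a linear system in $b,b'$ with determinant $(x_1^2+x_1x_2+x_2^2)^2\ne0$. So $x_1$ and $x_2$ determine the core, and there are at most $q^2$ choices. The case of two vertices in $Z$ is symmetric.

\subsection{Part sizes $(3,3,3)$}
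By Lemma~\ref{lem:six} we have $e\ge7$, so some $x\in X$ has degree $3$. Label the vertices so that its edges are $(x,y_i,z_i)$ for $i=1,2,3$. Then $\rho=\sigma$, and Lemma~\ref{lem:shape} gives $O(q^2)$ cores.

\subsection{Part sizes $(3,3,4)$}
View the core as a partially filled $3\times3$ array, whose symbols are the vertices in the largest part. If $e=9$, one symbol occurs three times, and deleting it leaves a configuration excluded by Lemma~\ref{lem:six}. So $e=8$, and each symbol occurs twice. Let the empty cell be $(3,3)$. If a symbol occurred twice in the upper left $2\times2$ block, deleting it would again contradict Lemma~\ref{lem:six}. Thus each symbol occurs once in that block and once outside it. Up to exchanging the first two rows, the array is
\[\begin{pmatrix}A&B&C\\ D&C&A\\ B&D&\cdot\end{pmatrix}.\]

Suppose first that the symbols lie in $X$. Let the rows be $y_1,y_2,y_3$ and the columns $z_1,z_2,z_3$. Use the notation of Lemma~\ref{lem:shape}, and put $\tau=1/\rho$. The pairs $(\mu,\kappa)$ of $A,B,C,D$ are
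\[(\sigma,0),\qquad(\tau,1),\qquad(\sigma+1,\sigma),\qquad\Big(\frac{\tau}{1+\tau},\frac{\tau}{1+\tau}\Big).\]
By (\ref{eq:conic}), the $4\times4$ determinant with rows $(1,\mu,\mu^2,\kappa^2)$ vanishes. As a rational function of $\tau$ and $\sigma$ it is not identically zero, since it equals $\sigma(\sigma+1)$ at $\tau=0$. So there are $O(q)$ possible pairs $(\rho,\sigma)$, and Lemma~\ref{lem:shape} gives $O(q^2)$ cores.

Suppose next that the symbols lie in $Z$; the case of $Y$ is symmetric. Let the rows be $y_1,y_2,y_3$ and the columns $x_1,x_2,x_3$. The symbols $A$ and $C$ give the first two equations below. Eliminating $y_3$ from the equations for $B$ and $D$ gives the third.
\begin{align*}
x_1^2y_1+x_3^2y_2&=x_1+x_3,\\
x_3^2y_1+x_2^2y_2&=x_2+x_3,\\
x_2^4y_1+x_1^4y_2&=(x_1+x_2)^3.
\end{align*}
The determinant of the augmented matrix must vanish. It is a nonzero polynomial in $x_1,x_2,x_3$, since at $x_3=0$ it equals
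\[x_1^6x_2+x_1x_2^6+x_1^2x_2^2(x_1+x_2)^3.\]
So there are $O(q^2)$ possible triples $(x_1,x_2,x_3)$. If $x_1x_2=x_3^2$, the first two equations force $x_2(x_1+x_3)=x_1(x_2+x_3)$, and hence $x_1=x_2$, which is false. Therefore these two equations determine $y_1$ and $y_2$. The equation for $B$ then determines $y_3$, and the symbols follow. Again there are $O(q^2)$ cores.

\subsection{Proof of Theorem~\ref{thm:core}}
We have shown that $G_q$ has at most $Kq^2$ cores on at most $10$ vertices, where $K$ is an absolute constant, and that each has at least six edges. Keep every edge independently with probability $\varepsilon$, and then delete one edge from each surviving core on at most $10$ vertices. The expected number of remaining edges is at least
\[\varepsilon\,\frac{q(q-1)}{2}-\varepsilon^6Kq^2,\]
which is $\Omega(q^2)$ for a small fixed $\varepsilon>0$. Given a large $n$, take $q=2^m$ with $m$ odd and $n/12<q\le n/3$, and add isolated vertices. \qed

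\section{Conclusion and remarks}\label{conclusion}
We have proved that
\begin{align*}
f_r(n,6r-9,6)=n^{2-o(1)}
\end{align*}
for every $r\ge3$. Together with \cite{RS,EFR,GeS}, this establishes the lower bound in Conjecture~\ref{conj:BES} for all $e\le8$. Our argument does not give the lower bound for general $e$. The next coordinate supplies only one new equation in Subsection~\ref{sub:latin}, which is enough for a grid but need not be enough for larger configurations. We also do not know whether $(\log n)^{2/3}$ in Theorem~\ref{thm:main} can be replaced by the $(\log n)^{1/2}$ of Behrend's bound.

Theorem~\ref{thm:core} does not decide whether $f_3(n,9,6)=o(n^2)$, but it shows that this cannot be proved through Conjecture~\ref{conj:core}. Let $v_0$ be the least integer such that every $n$-vertex $3$-graph with no core on at most $v_0$ vertices has $o(n^2)$ edges. By Theorem~\ref{thm:core} and \cite{SS}, we have $11\le v_0\le15$. We leave its exact value as an open problem.

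\end{document}
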